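\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}\newcommand{\Q}{\mathcal Q}\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The Szeg\H o projection of a symmetric domain]{The Szeg\H o projection on the boundary of a bounded symmetric domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Szeg\H o projection for surface measure on the topological boundary of an irreducible bounded symmetric domain in $\C^n$ of rank $r\geq2$. For domains of tube type we prove that it is bounded on $L^q$ if and only if $\frac{3n-r}{2n}<q<\frac{3n-r}{n-r}$. For all such domains, of tube type or not, we show that the Szeg\H o and Bergman projections have the same critical exponent, and that this exponent is greater than $3$. As an application we identify the dual of the Hardy space $H^q$ in that range.
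\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the 1920s, M. Riesz proved that the orthogonal projection of $L^2(\mathbb T)$ onto the Hardy space is bounded on $L^q$ for $1<q<\infty$. For a domain $D\subset\C^n$, the corresponding operator is the Szeg\H o projection $S$, defined by means of the surface measure on $\partial D$. Riesz's theorem was extended to the ball by Kor\'anyi and V\'agi \cite{KV}, to smooth strongly pseudoconvex domains by Phong and Stein \cite{PS}, to convex domains of finite type by McNeal and Stein \cite{MS}, and to strongly pseudoconvex domains of class $C^2$ by Lanzani and Stein \cite{LS}. On less regular domains it can fail for some or all $q\neq2$ (see \cite{CY,MZ}).

None of these theorems applies to an irreducible bounded symmetric domain of rank $r\geq 2$, such as the unit ball of the $r\times r$ matrices. Its boundary has corners, and through almost every boundary point there is a complex disc contained in the boundary. For these domains, attention has gone to the projection on the much smaller Shilov boundary. B\'ekoll\'e and Bonami \cite{BB} showed that in the tube case that operator is bounded on $L^q$ only for $q=2$; see \cite{BG} for later results. For the projection $S$ on the whole boundary, we know of no earlier $L^q$ estimate with $q\neq2$.

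This paper solves the problem for every domain of tube type: $S$ is bounded on $L^q(\partial D)$ if and only if
\begin{equation}\label{range}
\frac{3n-r}{2n}<q<\frac{3n-r}{n-r}
\end{equation}
(Theorem~\ref{main}). For instance, the range is $5/4<q<5$ for $2\times2$ matrices, and the upper endpoint is $3+4/(n-2)$ for the Lie ball in $\C^n$ and $13/4$ for the exceptional domain in $\C^{27}$. Behind this result is a comparison that holds for all irreducible bounded symmetric domains: the ranges of boundedness of the Szeg\H o and Bergman projections have the same endpoints (Theorem~\ref{comparison}). Outside the tube case we obtain an explicit interval containing $[3/2,3]$, but we do not compute the exact endpoints.

In Section 2 we fix the definitions and prove the easy half of the comparison, which passes from $S$ to the Bergman projection (Proposition~\ref{easy}). It uses the theorem of Aguilar-Hern\'andez, Contreras and Rodr\'iguez-Piazza \cite{ACR} on the Bergman projection of the disc in norms where one integrates along the radii first.

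Section 3 contains the central estimate. Boundedness of the Bergman projection controls one distance to the boundary at a time, while $S$ requires a square function over all distances. As in \cite{ACR}, we discretize the distance and use the duality with maximal functions of Fefferman and Stein \cite{FS}. The difficulty is that the kernel is not absolutely integrable along the flat directions of the boundary, in the sense needed for the full range \eqref{range}, and those directions do not shrink with the scale. We cut the kernel into pieces of exponentially small norm and show that summing a piece over all scales costs only a polynomial factor (Lemma~\ref{dilates}). Results of this kind for Fourier multipliers on $\R^n$ are due to Carbery \cite{Ca} and Seeger \cite{Se}. Our proof combines the splitting behind the Burkholder--Rosenthal inequality \cite{Bu} with the transference method on amenable groups \cite{CW}.

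In Section 4 we prove the estimate for the Bergman projection that is needed to reach \eqref{range}. B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR} showed that \eqref{range} is necessary for this projection and that $\max\{q,q'\}<3+r/(n-r)$ is sufficient. In rank two, the gap was closed by the decoupling theorem of Bourgain and Demeter \cite{BD}; see \cite{BGN} and, for the general theory, \cite{CP}. Having no reference for higher rank, we give a proof. It follows the scheme of \cite{BBGR} and applies decoupling once for each row of a matrix. In the last section we put these results together and describe the dual of the Hardy space (Corollary~\ref{dual}).

We write $q'$ for the conjugate exponent of $q$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants, and these constants, like $C$, depend only on the domain and on parameters that have been fixed. A barred integral is a mean value.

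\section{Definitions and first properties}

The structure theory recalled in this section can be found in \cite{FK,Lo,Sa}.

\subsection{The two projections}
Let $D\subset\C^n$ be an irreducible bounded symmetric domain of rank $r\geq2$ in its circular realization. Let $d$ and $b$ be its characteristic multiplicities and $\gamma=2+d(r-1)+b$ its genus. The domain is of tube type when $b=0$, and in that case $n/r=1+d(r-1)/2$.

Let $\mathbb K$ be the identity component of the group of linear automorphisms of $D$. Fix a frame $c_1,\dots,c_r$ of minimal tripotents and put $e=c_1+\dots+c_r$. We use the $\mathbb K$-invariant Hermitian product for which the $c_j$ are orthonormal, and denote its real part by $\langle\cdot,\cdot\rangle$. Every point has the form $z=k\sum s_jc_j$ with $k\in\mathbb K$ and $s_1\geq\dots\geq s_r\geq0$, and $D$ is the unit ball of the norm $\|z\|=s_1$. The Bergman kernel is $K_D=C\,\mathsf h^{-\gamma}$, where $\mathsf h(z,w)$ is a polynomial in $z$ and $\bar w$ with $\mathsf h(0,w)=1$ and $\mathsf h(z,z)=\prod(1-s_j^2)$.

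On any domain, $dV$ denotes volume, $\sigma$ surface measure on the boundary, and $\delta(z)$ the Euclidean distance to the boundary.

\begin{definition}
The Hardy space $H^q$ is the closure of the holomorphic polynomials in $L^q(\partial D,\sigma)$. The Szeg\H o projection $S$ is the orthogonal projection of $L^2(\partial D,\sigma)$ onto $H^2$. The Bergman projection $P_D$ is the orthogonal projection of $L^2(D)$ onto its holomorphic functions.
\end{definition}

At a boundary point $k\sum s_jc_j$, the hyperplane $\langle z,kc_1\rangle=1$ supports $D$, and its distance to the origin is $1$. Hence $\delta(z)=1-\|z\|$ and, in the coordinates $z=\rho\zeta$ with $\zeta\in\partial D$, we have $dV=\rho^{2n-1}\,d\rho\,d\sigma(\zeta)$. Homogeneous polynomials of different degrees are orthogonal for both measures, and those of degree $l$ satisfy $\int_{\partial D}|p|^2d\sigma=2(l+n)\int_D|p|^2dV$. If $S_l$ denotes the projection of $L^2(\sigma)$ onto them, and also its kernel, we obtain
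\begin{equation}\label{kernels}
S=\sum_{l\geq0}S_l,\qquad K_D(z,w)=\sum_{l\geq0}2(l+n)S_l(z,w).
\end{equation}

We regard $L^q(\partial D,L^p[0,1])$ as a space of functions on $D$, with the integral in $\rho$ taken first.

\begin{proposition}\label{easy}
Let $1<q<\infty$ and suppose that $S$ is bounded on $L^q(\sigma)$. Then $P_D$ is bounded on $L^q(D)$, and on $L^q(\partial D,L^p[0,1])$ for every $p$ between $2$ and $q$.
\end{proposition}

\begin{proof}
Let $F$ be a polynomial in $z$ and $\bar z$, and put $\tilde F(\rho\zeta)=S[F(\rho\,\cdot)](\zeta)$. The map $F\mapsto\tilde F$ is bounded on $L^q(\partial D,L^p[0,1])$ for $p=q$ by Fubini's theorem, for $p=2$ by the Marcinkiewicz--Zygmund theorem, and in between by interpolation. Let $P_{\mathbb D}$ be the Bergman projection of the disc. Comparing Taylor coefficients in \eqref{kernels} gives
$$
\lambda^{n-1}P_DF(\lambda\zeta)=P_{\mathbb D}\big[\mu\mapsto\mu^{n-1}\tilde F(\mu\zeta)\big](\lambda),\qquad |\lambda|<1,\ \zeta\in\partial D.
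$$
By \cite[Theorem 4.3]{ACR}, $P_{\mathbb D}$ is bounded on $L^q(\mathbb T,L^p[0,1])$ for $1<p,q<\infty$. We apply this on each slice and integrate in $\zeta$. The factor $\lambda^{n-1}$ is harmless, because $K_D$ is bounded when one of its variables lies in $\frac12D$. For the same reason the case $p=q$ gives the assertion on $L^q(D)$.
\end{proof}

\subsection{The Siegel domain}
The Cayley transform $\mathcal C$ maps $D$ onto a convex domain
$$
\U=\{(x,u)\in V_\C\times W:\ \im x-\Phi(u,u)\in\Omega\}.
$$
Here $V$ is a simple Euclidean Jordan algebra with identity $e$, Jordan frame $c_1,\dots,c_r$, determinant $\Delta$ and symmetric cone $\Omega$, and $\Phi$ is an $\Omega$-positive Hermitian map. In the tube case $W=\{0\}$. The map $\mathcal C$ is biholomorphic from $\{\mathsf h(z,e)\neq0\}$ onto a neighborhood of $\overline\U$. The Bergman kernel of $\U$ is
$$
K\big((x,u),(x',u')\big)=C\,\Delta\Big(\frac{x-\overline{x'}}{2i}-\Phi(u,u')\Big)^{-\gamma}.
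$$
Since $|\Delta(y+iy')|\geq\Delta(y)$ for $y\in\Omega$ and $y'\in V$, and $\Delta$ is increasing on $\Omega$,
\begin{equation}\label{bounded}
|K((x,u),w)|\lesssim\Delta(\im x-\Phi(u,u))^{-\gamma},\qquad w\in\overline\U.
\end{equation}

The next lemma is the localization principle of \cite{BB}.

\begin{lemma}\label{transfer}
\begin{enumerate}
\item There is a finite covering of $\overline D$ by Euclidean balls $O_i$ such that, for each pair $i,j$, some map $\mathcal C\circ k$ with $k\in\mathbb K$ is biholomorphic near the closure of $3O_i\cup3O_j$.
\item $P_D$ is bounded on $L^q(D)$ if and only if $P_\U$ is bounded on $L^q(\U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $z$, the function $k\mapsto\mathsf h(kz,e)$ is real analytic on $\mathbb K$ and has mean $1$ over the scalar rotations. So the product of two such functions is not identically zero, and (1) follows from the compactness of $\overline D\times\overline D$.

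By the transformation rule for Bergman kernels, $1_{O_i}P_D1_{O_j}$ is a compression of $P_\U$, up to a change of variables and factors that are bounded above and below. This gives one implication in (2). In the same way, if $P_D$ is bounded, so is the compression of $P_\U$ to $\U\cap\{|z|<1\}$. The dilations $(x,u)\mapsto(t^2x,tu)$ commute with $P_\U$ and remove the restriction.
\end{proof}

Let $\beta$ denote the Bergman distance of $\U$.

\begin{lemma}\label{tail}
There is $\varepsilon>0$ such that the operator with kernel $|K(z,w)|1_{\{\beta(z,w)>R\}}$ has norm at most $Ce^{-\varepsilon R}$ on $L^2(\U)$, for all $R\in\R$.
\end{lemma}

\begin{proof}
The operator is unitarily equivalent to the one on $L^2(D,K_D(z,z)dV)$ with the invariant kernel
$$
\kappa(z,w)=|K_D(z,w)|\,K_D(z,z)^{-1/2}K_D(w,w)^{-1/2}\,1_{\{\beta(z,w)>R\}}.
$$
Schur's test with Harish-Chandra's spherical function $\Xi$ bounds its norm by $\int\kappa(0,z)\,\Xi(z)K_D(z,z)\,dV$. Write $z=k\sum(\tanh t_j)c_j$ with $t_1\geq\dots\geq t_r\geq0$, and let
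$$
\varrho(t)=\sum_j(1+b+d(r-j))\,t_j\leq(\gamma-1)\sum_j t_j
$$
be the half sum of the positive roots. Then $\beta(0,z)\asymp|t|$ and $\kappa(0,z)\leq\prod(\cosh t_j)^{-\gamma}$. The invariant measure has density $O(e^{2\varrho(t)})$, and $\Xi(z)\lesssim(1+|t|)^Ce^{-\varrho(t)}$ by \cite[Proposition 7.15]{Kn}. So the norm is at most a constant times $\int_{|t|>R/C}(1+|t|)^Ce^{-\sum t_j}\,dt$.
\end{proof}

\subsection{A group on the boundary}
Put $c=c_1$, $o=(ie,0)$ and $o'=o-ic$. The Iwasawa group $NA$ associated with the ordered frame acts simply transitively on $\U$ by complex affine maps. The group $A$ consists of linear maps $a(t_1,\dots,t_r)$, $t_j>0$, which send $c_j$ to $t_j^2c_j$. The roots of $N$ are $2\epsilon_j$, $\epsilon_i\pm\epsilon_j$ for $i<j$ and, if $b>0$, $\epsilon_j$. The linear part of each element of $N$ fixes $c$.

The roots involving $\epsilon_1$ generate a normal subgroup $H$. It is a Heisenberg group, and its center consists of the translations by $\R c$. Let $Y$ be generated by the other root groups and by $A'=\{a\in A:t_1=1\}$, and set
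$$
G=NA'=H\rtimes Y,\qquad \tau_t=a(t,1,\dots,1),\qquad\theta_t(g)=\tau_tg\tau_t^{-1}.
$$
The automorphisms $\theta_t$ fix $Y$ pointwise and are the usual dilations on $H$. We take a symmetric, subadditive norm on $H$ with $|\theta_th|=t|h|$, and write $B(t)=\{h\in H:|h|\leq t\}$.

We have $\tau_to'=o'$ and $g\tau_to=go'+it^2c$ for $g\in G$. Therefore $g\mapsto go'$ identifies $G$ with a subset $\Gamma$ of $\partial\U$, and each point of $\U$ can be written uniquely as $p+isc$ with $p\in\Gamma$ and $s>0$. Let $\pi$ be the real orthogonal projection along $ic$, and let $m$ be the measure on $\Gamma$ that corresponds under $\pi$ to Lebesgue measure. If $\nu$ is the inner unit normal, then
\begin{equation}\label{measure}
dV=dm(p)\,ds,\qquad dm=\langle\nu,ic\rangle\,d\sigma .
\end{equation}
The second identity holds on all of $\partial\U$, because a boundary point with $\langle\nu,ic\rangle>0$ belongs to $\Gamma$.

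As a measure on $G$, $dm=\chi(g)\,dg$, where $\chi(g)$ is the real Jacobian of $g$ and $dg$ is a left Haar measure. We write $|E|$ for the Haar measure of $E$. Let $\omega$ be the reciprocal of the product of $\chi$ and the modular function. Then
\begin{equation}\label{omega}
\int_G\phi(xg)\,dm(x)=\omega(g)\int_G\phi\,dm,\qquad\int_{E^{-1}}\omega\,dm=|E|,
\end{equation}
and $\omega=1$ on $N$. In particular, $m$ is invariant under right translations by $H$. The Hardy--Littlewood theorem on each coset $xH$ shows that
$$
\M w(x)=\sup_{t>0}\fint_{B(t)}|w(xh)|\,dh
$$
is bounded on $L^s(m)$ for $s>1$.

Finally, put $U_R=\{g\in G:\beta(o,go)\leq R\}$. These sets are compact and symmetric, and $U_RU_{R'}\subset U_{R+R'}$.

\begin{lemma}\label{folner}
There is $C$ such that the following hold for all $R\geq1$.
\begin{enumerate}
\item If $hy\in U_R$ with $h\in H$ and $y\in Y$, then $|h|\leq e^{CR}$, and $|y^{-1}h'y|\leq e^{CR}|h'|$ for all $h'\in H$.
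\item There is a compact set $E\subset U_{CR}$ with $|E|>0$ and $|U_RE|\leq C|E|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Cartan decomposition gives $\beta(o,go)\asymp\log\|\Ad g\|$, the adjoint action being on the Lie algebra of all automorphisms of $\U$. If $g=a\exp Z$ with $a\in A'$ and $\exp Z\in N$, then $\Ad g$ is triangular with diagonal $\Ad a$. Moreover, $Z$ and $\Ad\exp Z$ are polynomial functions of each other. Hence
$$
1+\beta(o,go)\asymp1+|\log a|+\log(1+|Z|).
$$
The splitting $N=H\rtimes(N\cap Y)$ is polynomial, so in (1) both $h$ and $y$ lie in $U_{CR}$. Since conjugation by $y$ commutes with $\theta_t$, (1) follows.

For (2), give $N$ a subadditive norm $|\cdot|_N$ that is homogeneous for the dilations defined by an element of the positive Weyl chamber. There is $C_1\geq1$ such that $|\log a_1|\leq C_1R$ and $|a^{-1}n_1a|_N\leq e^{C_1R}$ whenever $a_1n_1\in U_R$ and $|\log a|\leq R$. Take
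$$
E=\{an:\ a\in A',\ |\log a|\leq R,\ |n|_N\leq e^{C_1R}\}.
$$
Since $a_1n_1an=a_1a\,(a^{-1}n_1a)\,n$, the set $U_RE$ is contained in $\{an:|\log a|\leq2C_1R,\ |n|_N\leq2e^{C_1R}\}$. Left Haar measure is $da\,dn$, so the two sets have comparable measure.
\end{proof}

\section{Square function estimates}

Throughout this section we assume that $P_\U$ is bounded on $L^{q_1}(\U)$, and we fix $q$ with $2<q<q_1$. We put $s=(q/2)'$, and norms are taken with respect to $m$ unless stated otherwise. For $f\in L^1(m)$, inequality \eqref{bounded} allows us to define the holomorphic function
$$
\Q f(z)=\int_\Gamma K(z,p)f(p)\,dm(p),\qquad z\in\U.
$$

\begin{theorem}\label{square}
For every $f\in L^1(m)\cap L^q(m)$,
$$
\Big\|\Big(\int_0^\infty|\Q f(\cdot+itc)|^2\,t\,dt\Big)^{1/2}\Big\|_q\lesssim\|f\|_q .
$$
\end{theorem}

To prepare the proof, we write the operators involved as convolutions. For a function $k$ on $G$ set
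$$
T^k_tf(x)=\int_Gk(g)\,f(x\,\theta_tg)\,dg.
$$
Composition with $\theta_t$ is a multiple of an isometry of $L^p(m)$. So the norm of $T_t^k$ on $L^p(m)$ does not depend on $t$, and we denote it by $[k]_p$. We have $K(z+itc,w)=K(z,w+itc)$, and $K(gz,gw)$ equals $K(z,w)$ divided by the real Jacobian of $g$, for $g\in NA$. It follows that
\begin{equation}\label{convolution}
t^2\,\Q f(xo'+2it^2c)=T_t^{\mathsf k}f(x),\qquad\text{where }\ \mathsf k(g)=K(o,go)\chi(g).
\end{equation}

\begin{lemma}\label{pieces}
There are $\varepsilon>0$ and bounded functions $\mathsf k_R$, $R=1,2,\dots$, supported in $U_{CR}$, such that $[\mathsf k_R]_q\lesssim e^{-\varepsilon R}$ and $\mathsf k=\sum_R\mathsf k_R$ pointwise. The partial sums are bounded in modulus by $|\mathsf k|$.
\end{lemma}

\begin{proof}
Let $\mathcal D=\{\zeta\in\C:|\zeta-i|<1/2\}$. For $f$ on $\Gamma$ define
$$
\tilde f(p+itc)=\frac1{|\mathcal D|}\int_\R1_{\mathcal D}(v+it)f(p-vc)\,dv.
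$$
The map $f\mapsto\tilde f$ is bounded from $L^p(m)$ to $L^p(\U)$ for every $p\geq 1$, and
$$
\int_\U\psi\tilde f\,dV=\int_\Gamma\Big(\fint_{\mathcal D}\psi(p+\zeta c)\,d\zeta\Big)f(p)\,dm(p).
$$
The kernel of $T_1^{\mathsf k}$ with respect to $m$ is $K(p+ic,p'+ic)$. The mean value property in both variables gives $\int T_1^{\mathsf k}f_1\,\overline{f_2}\,dm=\int P_\U\tilde f_1\,\overline{\tilde f_2}\,dV$ for $f_1,f_2\in C_c(G)$. Hence $[\mathsf k]_{q_1}<\infty$. The discs $p+\mathcal Dc$ are images of a single one under $G$, so their $\beta$-diameter is bounded. The same computation with the subharmonic function $|K|$, together with Lemma~\ref{tail}, therefore yields
\begin{equation}\label{L2tail}
\big[\,|\mathsf k|\,1_{G\setminus U_R}\big]_2\lesssim e^{-\varepsilon R},\qquad R\geq0.
\end{equation}

Take $E$ from Lemma~\ref{folner}, and put $E'=U_RE$ and $\varphi_R(g)=|E\cap gE'|/|E|$. Then $0\leq\varphi_R\leq1$, $\varphi_R=1$ on $U_R$, and $\varphi_R$ is supported in $U_{CR}$. By Fubini's theorem,
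$$
T_1^{\mathsf k\varphi_R}f(x)=\fint_{xE}T_1^{\mathsf k}\big(f1_{g(E')^{-1}}\big)(x)\,dg.
$$
Jensen's inequality gives
$$
\|T_1^{\mathsf k\varphi_R}f\|_{q_1}^{q_1}\leq\frac{[\mathsf k]_{q_1}^{q_1}}{|E|}\int_G\|f1_{g(E')^{-1}}\|_{q_1}^{q_1}\,dg=[\mathsf k]_{q_1}^{q_1}\frac{|E'|}{|E|}\|f\|_{q_1}^{q_1}.
$$
Thus $[\mathsf k\varphi_R]_{q_1}\lesssim1$, uniformly in $R$. Set $\varphi_0=0$ and $\mathsf k_R=\mathsf k(\varphi_R-\varphi_{R-1})$. For $R\geq2$ this function vanishes on $U_{R-1}$, so \eqref{L2tail} shows that $[\mathsf k_R]_2\lesssim e^{-\varepsilon R}$. The Riesz--Thorin theorem gives the estimate on $L^q$, with a smaller $\varepsilon$.
\end{proof}

The following lemma passes from one scale to all of them. We write $\mathcal A_t\phi(x)=\fint_{B(t)}\phi(xh)\,dh$.

\begin{lemma}\label{dilates}
Let $R\geq1$ and let $k$ be bounded and supported in $U_R$. Let $t_j=2^jt_0$, $j\in\Z$, with $t_0>0$. Then
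$$
\Big\|\Big(\sum_j\mathcal A_{t_j}|T^k_{t_j}f_j|^2\Big)^{1/2}\Big\|_q\leq CR^{1/2}\,[k]_q\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_q,
$$
where $C$ does not depend on $k$, $R$ or $t_0$.
\end{lemma}

\begin{proof}
We may assume that $[k]_q=1$ and $\|(\sum|f_j|^2)^{1/2}\|_q=1$. Put $\phi_j=|T_{t_j}^kf_j|^2$. Take $w\geq0$ with $\|w\|_s=1$, and define
$$
w_j=\sup_{i\geq j}\mathcal A_{t_i}w\leq\M w.
$$
The operators $\mathcal A_t$ are symmetric. By duality, it suffices to show that $\sum_j\int\phi_jw_j\,dm\lesssim R$. Since $hB(t_i)\subset B(2t_i)$ for $|h|\leq t_i$, we have
\begin{equation}\label{constant}
w_j(xh)\lesssim\M w(x),\qquad |h|\leq t_j.
\end{equation}

Take $E$ from Lemma~\ref{folner} and put $E'=U_RE\subset U_{CR}$. By that lemma we can choose $\rho\geq1$ and an integer $1\leq L\lesssim R$ such that
\begin{equation}\label{choice}
|h|\leq\rho,\qquad|y^{-1}uhy|\leq2^L\qquad\text{for all }hy\in(E')^{-1},\ u\in B(\rho).
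\end{equation}
We split $w_j=(w_j-w_{j+L})+w_{j+L}$ and treat the two terms separately.

\medskip\noindent{\bf Step 1.} We have $\sum_j\int\phi_j(w_j-w_{j+L})\,dm\lesssim L$.

The sequence $w_j$ is decreasing, so
$$
\sum_j(w_j-w_{j+L})^s\leq(\M w)^{s-1}\sum_j(w_j-w_{j+L})\leq L(\M w)^s.
$$
Also $\sum_j\|\phi_j\|_{q/2}^{q/2}\leq\sum_j\|f_j\|_q^q\leq1$, because $q\geq2$. H\"older's inequality gives the claim.

\medskip\noindent{\bf Step 2.} Let $X=\sum_j\int\phi_jw_{j+L}\,dm$. For $g=hy\in(E')^{-1}$ and a sequence $\psi=(\psi_j)$ of nonnegative functions, define
$$
\Sigma_g\psi(x)=\sum_j\fint_{B(\rho)}\psi_j\big(x\,\theta_{t_j}(y^{-1}uhy)\big)\,du.
$$
Then, uniformly in $g$,
\begin{equation}\label{twosides}
X\lesssim\|\Sigma_g\phi\|_{q/2},\qquad\|\Sigma_g\psi\|_{q/2}\lesssim\Big\|\sum_j\psi_j\Big\|_{q/2}.
\end{equation}

Indeed, $m$ is invariant under right translations by $H$, so $X=\int\Sigma_g\big((\phi_jw_{j+L})_j\big)\,dm$. By \eqref{constant} and \eqref{choice}, this is at most $C\int\Sigma_g\phi\cdot\M w\,dm$, which proves the first inequality. For the second, note that $(uh)^{-1}\in B(2\rho)$. Hence, for $v\geq0$,
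$$
\int v\,\Sigma_g\psi\,dm\lesssim\int\Big(\sum_j\psi_j(x)\Big)\,\M[v(\cdot\,y)](xy^{-1})\,dm(x).
$$
By \eqref{omega}, the operator $v\mapsto\M[v(\cdot\,y)](\cdot\,y^{-1})$ has the same norm on $L^s(m)$ as $\M$. Duality completes the proof of \eqref{twosides}.

\medskip\noindent{\bf Step 3.} We have $X\lesssim1$.

Let $\mathcal H$ be the $\ell^2$-sum over $j\in\Z$ of copies of $L^2(B(\rho))$, with normalized measure. For each $x\in G$ define $F_x:G\to\mathcal H$ by
$$
F_x(g)=\big(f_j(x\,\theta_{t_j}(ug))\big)_{j\in\Z,\ u\in B(\rho)}.
$$
Since $\theta_t$ is an automorphism, $T_1^kF_x(g)$ is given by the same expression with $T_{t_j}^kf_j$ in place of $f_j$. For $g=hy$ we have $x\,\theta_t(ug)=xy\,\theta_t(y^{-1}uhy)$. Therefore
$$
\|F_x(g)\|_{\mathcal H}^2=\Sigma_g\big((|f_j|^2)_j\big)(xy),\qquad\|T_1^kF_x(g)\|_{\mathcal H}^2=\Sigma_g\phi(xy).
$$
From \eqref{omega} and \eqref{twosides} we get, for $g\in(E')^{-1}$,
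\begin{equation}\label{integrated}
\int\|F_x(g)\|_{\mathcal H}^q\,dm(x)\lesssim\omega(g),\qquad\omega(g)X^{q/2}\lesssim\int\|T_1^kF_x(g)\|_{\mathcal H}^q\,dm(x).
\end{equation}

By the Marcinkiewicz--Zygmund theorem, $T_1^k$ has norm one on $L^q(m;\mathcal H)$. The values of $T_1^kF_x$ on $E^{-1}$ depend only on the values of $F_x$ on $E^{-1}U_R=(E')^{-1}$. So, for almost every $x$,
$$
\int_{E^{-1}}\|T_1^kF_x(g)\|_{\mathcal H}^q\,dm(g)\leq\int_{(E')^{-1}}\|F_x(g)\|_{\mathcal H}^q\,dm(g).
$$
We integrate in $x$ and use \eqref{integrated} and \eqref{omega}. The result is $|E|\,X^{q/2}\lesssim|E'|\lesssim|E|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{square}]
Put $F=\Q f$ and $F'(z)=\frac d{dv}F(z+ivc)\big|_{v=0}$. Let $\mathcal P_vf$ be the Poisson integral of $f$ at height $v$ along the lines $p+\R c\subset\Gamma$. The function $\zeta\mapsto K(z,p+\zeta c)$ is antiholomorphic and bounded on the closed upper half-plane. It follows that $F(z+ivc)=\Q(\mathcal P_vf)(z)$. Define
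$$
f_t=v\,\partial_v\mathcal P_vf\big|_{v=t^2},\qquad\Psi_t(x)=t^4F'(xo'+3it^2c).
$$
Then $\Psi_t=T_t^{\mathsf k}f_t$ by \eqref{convolution}. Since $f_t\in L^1(m)$, dominated convergence gives $\Psi_t=\sum_RT_t^{\mathsf k_R}f_t$ pointwise.

The Littlewood--Paley inequality on the line gives $\|(\sum_j|f_{t_j}|^2)^{1/2}\|_q\lesssim\|f\|_q$ for $t_j=2^jt_0$, uniformly in $t_0$. By Lemmas~\ref{pieces} and \ref{dilates},
$$
\Big\|\Big(\sum_j\mathcal A_{t_j}|\Psi_{t_j}|^2\Big)^{1/2}\Big\|_q\lesssim\sum_{R\geq1}R^{1/2}e^{-\varepsilon R}\|f\|_q\lesssim\|f\|_q.
$$
Integrating over $t_0\in[1,2]$, we see that $\mathcal G=\int_0^\infty\mathcal A_t|\Psi_t|^2\,\frac{dt}t$ satisfies $\|\mathcal G\|_{q/2}\lesssim\|f\|_q^2$.

Next we remove the averages. Let $Y_0$ be a compact neighborhood of the identity in $Y$. The points $yho'+3iv^2c$ with $y\in Y_0$, $h\in B(1/2)$ and $1/2\leq v\leq2$ fill a neighborhood of $o'+3ic$. The mean value inequality for the holomorphic function $F'\circ(x\tau_t)$ gives
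$$
|\Psi_t(x)|^2\lesssim\int_{Y_0}\int_{1/2}^2\mathcal A_{vt}|\Psi_{vt}|^2(xy)\,dv\,dy.
$$
Consequently, for $p=xo'$,
$$
\int_0^\infty|F'(p+itc)|^2\,t^3\,dt\asymp\int_0^\infty|\Psi_t(x)|^2\,\frac{dt}t\lesssim\int_{Y_0}\mathcal G(xy)\,dy.
$$
By \eqref{omega}, the right side has $L^{q/2}$ norm at most $C\|f\|_q^2$. Finally, $F(p+itc)\to0$ as $t\to\infty$ by \eqref{bounded}. Hardy's inequality then bounds $\int_0^\infty|F(p+itc)|^2\,t\,dt$ by the left side.
\end{proof}

We shall use the theorem in a form that does not depend on the direction of the rays. Given $C_0>1$ and a function $w\geq0$ on the boundary of a domain, put
\begin{equation}\label{sharp}
w^\sharp(z)=\delta(z)^{1-2n}\int_{|\zeta-z|<C_0\delta(z)}w(\zeta)\,d\sigma(\zeta).
\end{equation}

\begin{corollary}\label{tent}
For each $C_0>1$, every $f\in L^1(m)\cap L^q(m)$ and every $w\geq0$ on $\partial\U$,
$$
\int_\U|\Q f|^2\,w^\sharp\,\delta\,dV\lesssim\|f\|_{L^q(m)}^2\,\|w\|_{L^s(\sigma)}.
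$$
\end{corollary}

\begin{proof}
Let $\mathcal Nw(p)=\sup_{t>0}w^\sharp(p+itc)$. Since $\U$ is convex, the part of $\partial\U$ in a ball of radius $\rho$ has area $O(\rho^{2n-1})$. So $\mathcal N$ maps $L^\infty(\sigma)$ to $L^\infty(m)$. A ball centered at $p+itc$ is mapped by $\pi$ onto a ball of the same radius centered at $\pi p$. Thus $\mathcal Nw(p)$ is dominated by the Hardy--Littlewood maximal function of the measure $\pi_*(w\,d\sigma)$ at $\pi p$, and $\mathcal N$ maps $L^1(\sigma)$ to weak $L^1(m)$. By interpolation, $\|\mathcal Nw\|_{L^s(m)}\lesssim\|w\|_{L^s(\sigma)}$.

As $\delta(p+itc)\leq t$, formula \eqref{measure} bounds the integral in the statement by
$$
\int_\Gamma\mathcal Nw(p)\int_0^\infty|\Q f(p+itc)|^2\,t\,dt\,dm(p).
$$
We conclude by H\"older's inequality and Theorem~\ref{square}.
\end{proof}

\section{Bergman projection}

In this section $D$ is of tube type. Thus $\U=V+i\Omega$, $\dim V=n$, and $\langle x,y\rangle=\tr(xy)$ on $V$.

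\begin{theorem}\label{bergman}
The projection $P_\U$ is bounded on $L^q(\U)$ for
$$
2\leq q<3+\frac4{d(r-1)}=\frac{3n-r}{n-r}.
$$
\end{theorem}

We use the notation of \cite[Chapters VI and VII]{FK}. Let $\Delta_j$ be the principal minors, with $\Delta_0=1$, and put $\lambda_j=\Delta_j/\Delta_{j-1}$. On $\Omega$ we have $0<\lambda_j\leq\tr$. We give $\Omega$ the Thompson metric, whose closed balls are the order intervals
$$
\mathcal B(\xi,R)=\{\xi':e^{-R}\xi\leq\xi'\leq e^R\xi\}.
$$
These balls are compact, and the linear automorphisms of $\Omega$ are isometries. For $q\geq2$ set
$$
a_j=\frac{(j-1)d}2,\qquad\alpha_j=\max\Big\{a_j\Big(\frac q2-1\Big),\ a_j(q-2)-1\Big\}.
$$
Here $\delta$ and $\delta_j$ denote parameters in $(0,1]$. All families are finite and consist of Schwartz functions.

\subsection{Decoupling}
We need the theorem of Bourgain and Demeter in the following standard form, obtained from their $\ell^2$ inequality and H\"older's inequality.

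\begin{theorem}[{\cite[Theorem 1.1]{BD}}]\label{BD}
Let $q\geq2$, $\varepsilon>0$, $C_0\geq1$ and $0<\kappa\leq1$. Let $\eta_\nu\in\R^l$ be $\kappa^{1/2}/C_0$-separated points with $|\eta_\nu|\leq C_0$. Suppose that $\widehat{h_\nu}$ is supported in
$$
\{(\eta,s)\in\R^l\times\R:\ |\eta-\eta_\nu|\leq C_0\kappa^{1/2},\ |s-|\eta|^2|\leq C_0\kappa\}.
$$
Then $\|\sum h_\nu\|_q^q\lesssim\kappa^{-\alpha-\varepsilon}\sum\|h_\nu\|_q^q$, where $\alpha=\max\{\frac l2(\frac q2-1),\frac l2(q-2)-1\}$.
\end{theorem}

Write the Peirce decomposition with respect to $c_r$ as $V=V'\oplus V_{1/2}\oplus\R c_r$, with points $\xi=(X,\eta,s)$. The algebra $V'$ has rank $r-1$, identity $e'$ and cone $\Omega'$, and $\dim V_{1/2}=2a_r$. The operator $L_X\eta=2X\eta$ on $V_{1/2}$ depends linearly on $X$ and is positive definite for $X\in\Omega'$. For $z\in V_{1/2}$, the Frobenius transformation
$$
\Fr_z(X,\eta,s)=\big(X,\ \eta+L_Xz,\ s+\langle z,\eta\rangle+\tfrac12\langle L_Xz,z\rangle\big)
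$$
is a linear automorphism of $\Omega$ that preserves $\Delta$ \cite[Section VI.3]{FK}. The functions
$$
X,\qquad v=L_X^{-1}\eta,\qquad\lambda_r=s-\tfrac12\langle L_X^{-1}\eta,\eta\rangle
$$
are coordinates that identify $\Omega$ with $\Omega'\times V_{1/2}\times(0,\infty)$. In them, $\Fr_z$ is the translation $v\mapsto v+z$.

The next proof uses the iteration of Pramanik and Seeger \cite{PrS}, which is also used for the light cone in \cite{BD}.

\begin{lemma}\label{row}
Let $\mathcal K\subset\Omega'$ be compact. Let $v_\nu\in V_{1/2}$ satisfy $|v_\nu|\leq C_0$, with at most $C_0$ of them in any cube of side $\delta^{1/2}$. Suppose that $\widehat{h_\nu}$ is supported in
$$
\{X\in\mathcal K,\ |\lambda_r|\leq C_0\delta,\ |v-v_\nu|\leq C_0\delta^{1/2}\}.
$$
Then $\|\sum h_\nu\|_q^q\lesssim\delta^{-\alpha_r-\varepsilon}\sum\|h_\nu\|_q^q$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
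Fix an integer $J>nq/\varepsilon$, and choose $\kappa\leq1$, a power of $4$, with $\kappa^J\leq\delta\leq4^J\kappa^J$. A smooth partition of unity in $X$ at scale $\kappa$ has $O(\kappa^{-n})$ terms, and these are uniformly bounded Fourier multipliers of $L^q$. At the cost of a factor $\kappa^{-nq}\lesssim\delta^{-\varepsilon}$, we may therefore assume that $|X-X_0|\lesssim\kappa$ on all the supports, for some $X_0\in\mathcal K$.

For a dyadic cube $I\subset V_{1/2}$ put $h_I=\sum_{v_\nu\in I}h_\nu$. Let $I$ have side $\rho=\kappa^{i/2}$ with $0\leq i<J$, and let $I'$ run over its dyadic subcubes of side $\kappa^{1/2}\rho$. We claim that
\begin{equation}\label{onestep}
\|h_I\|_q^q\lesssim\kappa^{-\alpha_r-\varepsilon}\sum_{I'}\|h_{I'}\|_q^q.
\end{equation}
After a Frobenius transformation, $I$ is centered at $0$. We have $\delta\lesssim\kappa\rho^2$, so $|v|\lesssim\rho$ on the support of $\widehat{h_I}$. On the support of $\widehat{h_{I'}}$ it follows that
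$$
\eta=L_{X_0}v_{I'}+O(\kappa^{1/2}\rho),\qquad s=\tfrac12\langle L_{X_0}^{-1}\eta,\eta\rangle+O(\kappa\rho^2),
$$
where $v_{I'}$ is the center of $I'$. Freeze the variables dual to $X$, and replace $(\eta,s)$ by $(\rho^{-1}(2L_{X_0})^{-1/2}\eta,\ \rho^{-2}s)$. Theorem~\ref{BD} with $l=2a_r$ applies, and integration in the frozen variables gives \eqref{onestep}.

Boundedly many unit cubes contain all the $v_\nu$, and each cube of side $\kappa^{J/2}$ contains boundedly many of them. Applying \eqref{onestep} $J$ times proves the lemma with $2\varepsilon$ in place of $\varepsilon$.
\end{proof}

\begin{proposition}\label{whitney}
Let $\xi_k\in\Omega$ be $1$-separated points with $\tr\xi_k\leq1$ and $\delta_j/2\leq\lambda_j(\xi_k)\leq\delta_j$ for $1\leq j\leq r$. Suppose that $\widehat{f_k}$ is supported in $\mathcal B(\xi_k,R_0)$. Then, for fixed $R_0$ and $\varepsilon>0$,
$$
\Big\|\sum_kf_k\Big\|_q^q\lesssim\prod_{j=1}^r\delta_j^{-\alpha_j-\varepsilon}\sum_k\|f_k\|_q^q.
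$$
\end{proposition}

\begin{proof}
We argue by induction on the rank. In rank one the number of terms is bounded.

Let $X_k$ be the $V'$-component of $\xi_k$. Choose a maximal $1$-separated subfamily of the $X_k$, and assign each index $k$ to a member $X^*$ of it at distance less than $1$ from $X_k$. Let $f_{X^*}$ be the sum of the $f_k$ assigned to $X^*$. The projection onto $V'$ preserves order, so the $V'$-frequencies of $f_{X^*}$ lie in the ball of $\Omega'$ with center $X^*$ and radius $R_0+1$. The induction hypothesis, with the other variables frozen, gives
$$
\Big\|\sum_kf_k\Big\|_q^q\lesssim\prod_{j<r}\delta_j^{-\alpha_j-\varepsilon}\sum_{X^*}\|f_{X^*}\|_q^q.
$$

Now fix $X^*$. The quadratic representation of $(X^*)^{-1/2}+c_r$ is an automorphism of $\Omega$ that preserves $s$ and $\lambda_r$ and sends $X^*$ to $e'$. After applying it, the $X_k$ lie in a fixed compact subset of $\Omega'$. The points $v_k=v(\xi_k)$ are then bounded, since $\frac12\langle L_{X_k}v_k,v_k\rangle\leq s(\xi_k)\leq1$.

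The map $(X,v,\lambda_r)\mapsto(X,\delta_r^{-1/2}(v-v_k),\delta_r^{-1}\lambda_r)$ is a linear automorphism of $\Omega$, and it sends $\xi_k$ into a fixed compact set. Hence $\lambda_r\asymp\delta_r$ and $|v-v_k|\lesssim\delta_r^{1/2}$ on $\mathcal B(\xi_k,R_0)$. The same map sends into a fixed compact set every $\xi_{k'}$ of the group with $|v_{k'}-v_k|\lesssim\delta_r^{1/2}$. By separation there are boundedly many such $k'$. Lemma~\ref{row} therefore applies to $f_{X^*}$, which completes the induction.
\end{proof}

\subsection{Boundedness}
Let $\mathcal T$ be the triangular group of the frame. Both $\mathcal T$ and its adjoint act simply transitively on $\Omega$, and $\det t=\Delta(te)^{n/r}$ for $t\in\mathcal T$.

\begin{proof}[Proof of Theorem~\ref{bergman}]
Take a maximal $1$-separated set of points $\xi_k=t_ke$ in $\Omega$, with $t_k\in\mathcal T$. Take also a smooth partition of unity $\psi_k$ on $\Omega$ such that $\psi_k$ is supported in $\mathcal B(\xi_k,2)$ and the functions $\psi_k\circ t_k$ are bounded in $C_c^\infty$, as in \cite[Section 3]{BBGR}. The supports have bounded overlap. Interpolating between $L^2$ and $L^\infty$,
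\begin{equation}\label{overlap}
\sum_k\|\check\psi_k*u\|_q^q\lesssim\|u\|_q^q.
\end{equation}
Put $\varepsilon_0=e^{-4}$. If $\hat u$ is supported in $\mathcal B(\xi_k,2)$, $y\in\Omega$ and $\mu\in\{0,n/r\}$, then
\begin{equation}\label{multiplier}
\big\|\big(\Delta^\mu e^{-\langle y,\cdot\rangle}\hat u\big)^\vee\big\|_q\lesssim\Delta(\xi_k)^\mu e^{-\varepsilon_0\langle y,\xi_k\rangle}\|u\|_q.
\end{equation}
Indeed, the change of variables $t_k$ reduces this to $\xi_k=e$. In that case all derivatives of the multiplier are $O(e^{-\varepsilon_0\tr y})$ on $\mathcal B(e,3)$, because $|y|\leq\tr y$.

Let $f\in C_c^\infty(\U)$ and write $f_y=f(\cdot+iy)$. The Paley--Wiener formula for the Bergman kernel \cite[Chapter XIII]{FK} gives $(P_\U f)_y=\sum_kF_{k,y}$ in $L^2(V)$, where
$$
\widehat{F_{k,y}}=e^{-\langle y,\cdot\rangle}\widehat{F_k},\qquad\widehat{F_k}(\xi)=C\,\psi_k(\xi)\Delta(\xi)^{n/r}\int_\Omega e^{-\langle y',\xi\rangle}\widehat{f_{y'}}(\xi)\,dy'.
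$$
By Fatou's lemma it suffices to estimate finite sums over $k$. The measures $\Delta(\xi_k)^{n/r}e^{-\varepsilon_0\langle y',\xi_k\rangle}dy'$ on $\Omega$ all have the same finite mass. So \eqref{multiplier}, Jensen's inequality and \eqref{overlap} give
\begin{equation}\label{analysis}
\sum_k\Delta(\xi_k)^{-n/r}\|F_k\|_q^q\lesssim\sum_k\int_\Omega\|\check\psi_k*f_{y'}\|_q^q\,dy'\lesssim\|f\|_{L^q(\U)}^q.
\end{equation}

For $y\in\Omega$ let $t_y\in\mathcal T$ be defined by $t_y^*e=y$, so that $\langle y,\xi\rangle=\tr(t_y\xi)$. Partition $\Omega$ into the sets
$$
\Lambda=\{\xi:\ M-1\leq\tr\xi<M,\ \ 2^{-l_j-1}<\lambda_j(\xi)/M\leq2^{-l_j}\ \text{ for all } j\},
$$
indexed by integers $M\geq1$ and $l_1,\dots,l_r\geq0$. Fix one of them. Proposition~\ref{whitney}, after the change of variables $t_y/M$, and \eqref{multiplier} give
\begin{equation}\label{synthesis}
\Big\|\sum_{k:\,t_y\xi_k\in\Lambda}F_{k,y}\Big\|_q^q\lesssim e^{-\varepsilon_0qM}\prod_j2^{l_j(\alpha_j+\varepsilon)}\sum_{k:\,t_y\xi_k\in\Lambda}\|F_k\|_q^q.
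\end{equation}

To integrate this in $y$ we need a volume bound. Let $\lambda_j^*$ be the $(r+1-j)$-th ratio of principal minors for the reversed frame. Then $\lambda_j(t_ye)=\lambda_j^*(y)$ and $\tr(t_ye)=\tr y$. By Gindikin's gamma integral \cite[Theorem VII.1.1]{FK},
$$
\int_\Omega e^{-\tr y}\prod_j\lambda_j^*(y)^{-u_j}\,dy<\infty\qquad\text{if }\ u_j<\frac nr-\frac{(r-j)d}2=1+a_j\ \text{ for all }j.
$$
Since $t_yt_k=t_{t_k^*y}$, a change of variables and Chebyshev's inequality yield
\begin{align*}
\operatorname{vol}\{y:t_y\xi_k\in\Lambda\}&=\Delta(\xi_k)^{-n/r}\operatorname{vol}\{y:t_ye\in\Lambda\}\\
&\lesssim\Delta(\xi_k)^{-n/r}M^n\prod_j2^{-l_j(1+a_j-\varepsilon)}.
\end{align*}
By \eqref{analysis}, the integral of \eqref{synthesis} over $y\in\Omega$ is therefore at most a constant times
$$
M^ne^{-\varepsilon_0qM}\prod_j2^{-l_j(1+a_j-\alpha_j-2\varepsilon)}\,\|f\|_{L^q(\U)}^q.
$$
We have $\alpha_1=0$. For $j\geq2$, the condition $\alpha_j<1+a_j$ is equivalent to $q<3+2/a_j$. It holds by hypothesis, since $a_j\leq a_r=d(r-1)/2$. For small $\varepsilon$, the $q$-th roots of the last bounds are thus summable in $M,l_1,\dots,l_r$, and Minkowski's inequality finishes the proof.
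\end{proof}

\section{Szeg\H o projection}

We return to an arbitrary irreducible bounded symmetric domain $D$ of rank $r\geq2$.

\begin{theorem}\label{comparison}
\begin{enumerate}
\item If $1<q<\infty$ and $S$ is bounded on $L^q(\partial D)$, then $P_D$ is bounded on $L^q(D)$.
\item If $2<q_1<\infty$ and $P_D$ is bounded on $L^{q_1}(D)$, then $S$ is bounded on $L^q(\partial D)$ for $q_1'<q<q_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is contained in Proposition~\ref{easy}. In (2) we may assume that $2<q<q_1$, since $S$ is self-adjoint. By Lemma~\ref{transfer}, the results of Section 3 apply. Put $s=(q/2)'$. Let $f$ be a polynomial in $z$ and $\bar z$, so that $Sf$ is a holomorphic polynomial, and define
$$
F(z)=\int_{\partial D}K_D(z,\zeta)f(\zeta)\,d\sigma(\zeta).
$$

\medskip\noindent{\bf Step 1.} It is enough to prove that
\begin{equation}\label{goal}
\int_D|F|^2\,w^\sharp\,\delta\,dV\lesssim\|f\|_{L^q(\sigma)}^2\,\|w\|_{L^s(\sigma)}
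\end{equation}
for all $w\geq0$, where $w^\sharp$ is defined by \eqref{sharp} with $C_0=1+2\sqrt r$.

By \eqref{kernels}, the derivative of $\lambda\mapsto2\lambda^nSf(\lambda\zeta)$ is $\lambda^{n-1}F(\lambda\zeta)$. We apply the reverse Littlewood--Paley inequality for the radial $g$-function \cite[Chapter XIV]{Zy} on each slice and integrate in $\zeta$. This gives
$$
\|Sf\|_q^2\lesssim\sup_{\|w\|_s=1}\int_{\partial D}\int_0^1|F(\rho\zeta)|^2(1-\rho)\,d\rho\ w(\zeta)\,d\sigma(\zeta).
$$
Now bound $|F(\rho\zeta)|^2$ by its mean over the ball $|z-\rho\zeta|<(1-\rho)/2$. On this ball, $\frac12(1-\rho)<\delta(z)<\frac32(1-\rho)$ and $|z-\zeta|<C_0\delta(z)$. By Fubini's theorem, the double integral is at most a constant times the left side of \eqref{goal}.

\medskip\noindent{\bf Step 2.} We transfer \eqref{goal} to $\U$.

Take the covering of Lemma~\ref{transfer}. By linearity, we may replace $f$ by a bounded function supported in one ball $O_j$, and restrict the integral to one ball $O_i$. The part where $\delta(z)$ is bounded below is trivial, since there $|F|\lesssim\|f\|_1$ and $w^\sharp\lesssim\|w\|_1$. So we may assume that $C_0\delta(z)$ is less than the radius of $O_i$.

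Let $\Theta=\mathcal C\circ k$ be the map associated with the pair $i,j$. It is bi-Lipschitz on $3O_i\cup3O_j$, and on this set it sends $D$ into $\U$ and $\partial D$ into $\partial\U$. Hence $\delta(\Theta z)\asymp\delta(z)$ and $w^\sharp(z)\lesssim w_1^\sharp(\Theta z)$. Here $w_1$ is the transplant of $w1_{2O_i}$ to $\partial\U$, and $w_1^\sharp$ is defined with a larger constant $C_0$. By the transformation rule for Bergman kernels, $|F(z)|\asymp|F_1(\Theta z)|$, where
$$
F_1(z)=\int_{\partial\U}K(z,p)f_1(p)\,d\sigma(p).
$$
The function $f_1$ is supported in a fixed bounded set, and $\|f_1\|_{L^q(\sigma)}\lesssim\|f\|_q$. It remains to prove \eqref{goal} on $\U$ for $F_1$, $f_1$ and $w_1$.

\medskip\noindent{\bf Step 3.} We decompose the surface measure.

Any element $c_l$ of the frame can be put in the first position. So Section 3 applies to each of the measures $dm_l=\langle\nu,ic_l\rangle\,d\sigma$ and to the corresponding operator $\Q_l$. For $p$ in a bounded part of $\partial\U$, the domain contains a ball of fixed radius about $p+ie$. By convexity,
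$$
\sum_{l=1}^r\langle\nu,ic_l\rangle=\langle\nu,ie\rangle\gtrsim1
$$
almost everywhere on that part. Put $f_2=f_1/\langle\nu,ie\rangle$. Then $F_1=\sum_l\Q_lf_2$, and $\|f_2\|_{L^q(m_l)}\lesssim\|f_1\|_{L^q(\sigma)}$ because $m_l\leq\sigma$. Corollary~\ref{tent}, applied $r$ times, gives the required estimate.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $D$ be an irreducible bounded symmetric domain of rank $r\geq2$, let $1<q<\infty$, and put $q_*=3+\frac4{d(r-1)}$.
\begin{enumerate}
\item The Szeg\H o projection is bounded on $L^q(\partial D,\sigma)$ for $q_*'<q<q_*$.
\item If $D$ is of tube type, it is unbounded for every other $q$. Thus it is bounded if and only if $\frac{3n-r}{2n}<q<\frac{3n-r}{n-r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $2<q_1<q_*$. By Theorem~\ref{bergman}, the Bergman projection of the tube $V+i\Omega$ is bounded on $L^{q_1}$. If $D$ is not of tube type, we use the unweighted case of \cite[Theorem 2.1]{BGN}: when the Bergman projection of the tube over a homogeneous cone is bounded on $L^{q_1}$, so is that of every homogeneous Siegel domain of type II over the same cone. In either case $P_\U$ is bounded on $L^{q_1}$. Lemma~\ref{transfer} and Theorem~\ref{comparison} give (1).

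Suppose now that $D$ is of tube type and $S$ is bounded on $L^q$. By Theorem~\ref{comparison} and Lemma~\ref{transfer}, $P_\U$ is bounded on $L^q$, and hence on $L^{q'}$. By the mean value property, $K(\cdot,ie)$ is the image under $P_\U$ of a radial bump function centered at $ie$. So it belongs to $L^q\cap L^{q'}$. But $K(\cdot,ie)\in L^p(\U)$ only if $p>\frac{3n-r}{2n}=q_*'$ \cite[Sections 1 and 2.3]{BBGR}. This proves (2).
\end{proof}

Combined with Proposition~\ref{easy}, the theorem gives estimates with the radial integral taken first.

\begin{corollary}
If $q_*'<q<q_*$ and $p$ lies between $2$ and $q$, then $P_D$ is bounded on $L^q(\partial D,L^p[0,1])$.
\end{corollary}

We finish with the duality of the Hardy spaces.

\begin{corollary}\label{dual}
Let $1<q<\infty$. If $q_*'<q<q_*$, the pairing $\int f\bar g\,d\sigma$ identifies $(H^q)^*$ with $H^{q'}$, with equivalent norms. If $D$ is of tube type, this is false for every other $q$.
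\end{corollary}

\begin{proof}
Suppose that $S$ is bounded on $L^q$, and hence on $L^{q'}$. By density, it maps $L^q$ onto $H^q$ and $L^{q'}$ onto $H^{q'}$. By the Hahn--Banach theorem, a functional on $H^q$ is represented by some $g\in L^{q'}$, and therefore by $Sg\in H^{q'}$. Moreover, for $g\in H^{q'}$ and $f\in L^q$ we have $\int f\bar g\,d\sigma=\int(Sf)\bar g\,d\sigma$. So $\|g\|_{q'}$ is comparable to the norm of the functional defined by $g$.

Conversely, suppose that the identification holds, and let $g$ be a polynomial in $z$ and $\bar z$. Then
$$
\|Sg\|_{q'}\lesssim\sup_f\Big|\int f\,\overline{Sg}\,d\sigma\Big|=\sup_f\Big|\int f\bar g\,d\sigma\Big|\leq\|g\|_{q'},
$$
where $f$ runs over the holomorphic polynomials with $\|f\|_q\leq1$. Thus $S$ is bounded on $L^{q'}$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
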